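\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\her}{\mathrm{her}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\wh}{\widehat}

\begin{document}

\title[$\Z$-stability from comparison]{$\Z$-stability from comparison for non-simple C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a separable nuclear C$^*$-algebra absorbs the Jiang--Su algebra if and only if it has strict comparison and no elementary subquotient. Comparison up to a fixed multiple is already enough. The new step is that these hypotheses force an exact C$^*$-algebra to be pure. We also show that the absence of elementary subquotients does not by itself imply the Global Glimm Property, which answers the Global Glimm Problem in the negative.
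\end{abstract}

\maketitle

\section{Introduction}

Simple nuclear C$^*$-algebras are classified under the hypothesis that they absorb the Jiang--Su algebra $\Z$, and so one wants conditions which imply absorption and are easier to test. Dadarlat, Phillips and Toms \cite{DPT} showed, without using classification, that an infinite dimensional unital simple AH algebra is $\Z$-stable if it has no dimension growth, or exponentially slow dimension growth. Toms \cite{T2} and Winter \cite{W} extended this to slow dimension growth and to subhomogeneous building blocks. We now know that the growth condition is needed only to secure strict comparison: every separable simple nuclear non-elementary C$^*$-algebra with strict comparison is $\Z$-stable (\cite{O1}; see also \cite{EHSSTW} and \cite{Th}).

In the presence of ideals there is one evident obstruction. A $\Z$-stable algebra is \emph{nowhere scattered}: none of its ideals has a nonzero elementary quotient. Two general sufficient conditions for a separable nuclear algebra to be $\Z$-stable have been found recently. The first is that it be nowhere scattered and of finite nuclear dimension \cite{O2}. The second is that it be \emph{pure}, that is, almost divisible with strict comparison \cite{O1}. Thiel \cite{Th} has shown that almost divisibility may here be replaced by the Global Glimm Property. This still leaves a divisibility hypothesis to be checked. Whether it holds in every nowhere scattered algebra is the Global Glimm Problem (\cite{TV2}, \cite[Problem LXXIII]{STW}).

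In this article we remove the divisibility hypothesis, and weaken the comparison hypothesis as well. We prove that \emph{a separable nuclear C$^*$-algebra is $\Z$-stable if and only if it is nowhere scattered and has strict comparison} (Theorem \ref{main}). In place of strict comparison it is enough to assume \emph{bounded comparison}: for some fixed $m$, a positive element $a$ is Cuntz below $m$ copies of $b$ whenever its rank is everywhere at most that of $b$. Finite nuclear dimension implies bounded comparison, so both of the conditions above are special cases. What we actually establish is that every exact nowhere scattered algebra with bounded comparison is pure (Theorem \ref{pure}). The passage from there to $\Z$-stability is the absorption theorem of the preprint \cite{O1}, which we use at no other point.

Two further results delimit the hypotheses. A nowhere scattered algebra with strict comparison has the Global Glimm Property even if it is not exact (Theorem \ref{nonexact}). Comparison, on the other hand, cannot be omitted: we construct a unital nowhere scattered approximately subhomogeneous algebra without two full orthogonal positive elements (Theorem \ref{example}). Thus the Global Glimm Problem has a negative answer.

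We should point out the nearest precedents for our arguments. The traceless case of Theorem \ref{pure}, that exact weakly purely infinite algebras are purely infinite, is proved in \cite{O3}. The relevance of common lower bounds in the Cuntz semigroup to the Global Glimm Property was identified by Thiel and Vilalta \cite{TV2}. Self-adjoint elements taking both signs in every irreducible representation are constructed in \cite{O2}, for tensor powers and by another method. Our use of exactness is modelled on the tensor norm test of Junge and Pisier \cite{JP}.

\section{Preliminaries}

\subsection{Generalities}

Ideals are closed and two-sided, and $\her(a)=\overline{aAa}$. We write $\Spec(A)$ for the space of classes of irreducible representations of $A$, and extend representations to matrices without change of notation. For $a\in A$ the function $\pi\mapsto\|\pi(a)\|$ is lower semicontinuous, and $\{\pi:\|\pi(a)\|\geq\epsilon\}$ is compact for $\epsilon>0$. Compact sets need not be Hausdorff or closed. An algebra is nowhere scattered if and only if none of its hereditary subalgebras has a finite dimensional irreducible representation \cite[Theorem 3.1]{TV1}.

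\subsection{The Cuntz semigroup}

We refer to \cite{APT} for the Cuntz semigroup $\Cu(A)$ and the relation $\ll$. For a rectangular matrix $x$ over $A$ we put $[x]=[x^*x]=[xx^*]$, so that $[xy]\leq[x],[y]$. For $x\in\Cu(A)$ we put $\infty x=\sup_k kx$. Then $[a]\leq\infty[b]$ if and only if $a$ lies in the ideal generated by $b$. Every class is the supremum of a $\ll$-increasing sequence, and we use this freely to replace the classes on the right of a relation $\ll$ by classes way below them. We need two further properties (\cite[Chapter 4]{APT}, \cite{R2}).
\begin{itemize}
\item[(O5)] If $x+y\leq z$, $x'\ll x$ and $y'\ll y$, then there is $c\geq y'$ with $x'+c\leq z\leq x+c$.
\item[(O6)] If $x'\ll x\leq y_1+\dots+y_k$, then there are $e_j\leq x,y_j$ with $x'\ll e_1+\dots+e_k$.
\end{itemize}

\begin{lem}\label{cuts}
Let $a,b$ be positive elements of a C$^*$-algebra and let $\epsilon>0$.
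\begin{enumerate}
\item[(i)] If $[a]\leq[b]$, then each positive $a'\in\her((a-\epsilon)_+)$ has the form $X^*bX$.
\item[(ii)] If $a-\epsilon\leq b$, then $[(a-\epsilon)_+]\leq[b]$.
\item[(iii)] If $x$ is any element with $\|x-a\|<\epsilon$, then $[(a-\epsilon)_+]\leq[x]$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite[Lemma 2.2]{KR}, $(a-\epsilon/2)_+$ has the form required in (i). So does $a'$, because $a'=(a')^{1/2}f(a)(a-\epsilon/2)_+f(a)(a')^{1/2}$ for a suitable positive function $f$. Put $g=(a-\epsilon)_+$. In (ii) we have $g^3\leq gbg$. In (iii) we have $\|xg\xi\|\geq(\epsilon-\|x-a\|)\|g\xi\|$ for all vectors $\xi$ in a faithful representation, so $gx^*xg$ dominates a positive multiple of $g^2$.
\end{proof}

\subsection{Comparison and divisibility}\label{compdiv}

A \emph{functional} is a map $\lambda:\Cu(A)\to[0,\infty]$ preserving zero, sums, order and suprema of increasing sequences. The \emph{rank} of $x$ is the function $\wh x(\lambda)=\lambda(x)$. If $A$ is exact, every functional is induced by a lower semicontinuous trace (\cite{H}, \cite[Section 4]{ERS}). We say that $A$ has \emph{strict comparison} if $x\leq y$ whenever $\wh x\leq\gamma\wh y$ for some $\gamma\in(0,1)$. This is the same as almost unperforation of $\Cu(A)$ \cite[Proposition 6.2]{ERS}.

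\begin{dfn}
A C$^*$-algebra $A$ has \emph{bounded comparison}, with constant $m\geq1$, if $\wh x\leq\wh y$ implies $x\leq my$ for all $x,y\in\Cu(A)$.
\end{dfn}

Closely related conditions appear in \cite{APTV} and \cite{F}. Bounded comparison passes to stabilisations. It also passes to hereditary subalgebras, since their Cuntz semigroups are order embedded in $\Cu(A)$ and functionals restrict. Strict comparison implies it with $m=2$.

Write $x<_sy$ if $(k+1)x\leq ky$ for some $k$. One says that $A$ has \emph{$d$-comparison} if $x<_sy_0,\dots,y_d$ implies $x\leq y_0+\dots+y_d$. This holds when $A$ has nuclear dimension at most $d$ \cite{R1}. If $\wh x\leq\wh y$, then $x'<_s2y$ for all $x'\ll x$ \cite[Section 2.2]{R2}. Hence $d$-comparison implies bounded comparison with $m=2(d+1)$.

The algebra $A$ is \emph{$d$-almost divisible} if for all $x'\ll x$ and $N\geq1$ there is $u$ with $Nu\leq x$ and $x'\leq(d+1)(N+1)u$. It is \emph{pure} if it has strict comparison and is $0$-almost divisible. It has the \emph{Global Glimm Property} if for all $x'\ll x$ there is $z$ with $2z\leq x$ and $x'\ll\infty z$. Equivalently, for all $a\in A_+$ and $\epsilon>0$, some square-zero element of $\her(a)$ generates an ideal containing $(a-\epsilon)_+$ \cite[Theorem 3.6]{TV2}. We shall use the following three results.

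\begin{thm}[{\cite[Corollary 4.3]{Th}}]\label{thiel}
Let $A$ be exact and have the Global Glimm Property. For $x'\ll x$ in $\Cu(A)$ and $k\geq2$, there is $u\in\Cu(A)$ with $k\wh u\leq\wh x$ and $\wh{x'}\leq(k+1)\wh u$.
\end{thm}

\begin{thm}[{\cite[Theorem 5.7]{APTV}}]\label{aptv}
A C$^*$-algebra which has $d$-comparison and is $d'$-almost divisible, for some $d$ and $d'$, is pure.
\end{thm}

\begin{thm}[{\cite[Theorem 1.2]{O1}}]\label{absorb}
Let $A$ be separable and nuclear, with $\Cu(A)$ almost unperforated. Suppose that for all $x\in\Cu(A)$ and $N\geq1$ there is $u$ with $Nu\leq x\leq(N+1)u$. Then $A\cong A\otimes\Z$.
\end{thm}

\subsection{Matrix cones}

By a \emph{cone} we mean a map $\phi:\M_k\to A$ of the form $\phi(u)=\Phi(\mathrm{id}_{(0,1]}\otimes u)$, where $\Phi:\mathrm{C}_0((0,1])\otimes\M_k\to A$ is a $*$-homomorphism. We have $[\phi(1)]=k[\phi(e_{11})]$. Cones lift along surjective $*$-homomorphisms \cite{L}. The first lemma below is a form of Glimm's lemma.

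\begin{lem}\label{glimm}
Let $A$ be nowhere scattered, let $l,r\in A$, and let $\pi\in\Spec(A)$ vanish on neither $l$ nor $r$. For each $k$ there is a cone $\phi:\M_k\to A$ with $\pi\circ\phi\neq0$ and $k[\phi(e_{11})]\leq[l],[r]$.
\end{lem}

\begin{proof}
Choose $a$ with $\pi(lar)\neq0$ and put $B=\her(|lar|)$. On its essential subspace $\pi|_B$ is irreducible, and so infinite dimensional. By Kadison's transitivity theorem, some C$^*$-subalgebra of $B$ leaves a $k$-dimensional subspace invariant and acts on it as all of $\M_k$. Lift the identity map of $\M_k$ to a cone in this subalgebra.
\end{proof}

\begin{lem}\label{cone}
Let $a,b$ be positive matrices over $A$, let $J$ be an ideal, and suppose that $k[b]\leq[a]$ holds in $\Cu(A/J)$. For each $\epsilon>0$ there is a cone $\phi:\M_k\to\her(a)$ such that $\pi\circ\phi$ is completely isometric whenever $\pi\in\Spec(A)$, $\pi(J)=0$ and $\|\pi(b)\|\geq\epsilon$.
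\end{lem}

\begin{proof}
Since cones lift, we may assume that $J=0$. Choose continuous $f,g:[0,\infty)\to[0,1]$ vanishing near $0$, with $fg=g$ and $g=1$ on $[\epsilon,\infty)$. By Lemma \ref{cuts}(i), $f(b)\otimes1_k=V^*V$ with $V=a^{1/2}X$. The map $x\mapsto VxV^*$ is a $*$-homomorphism on $\her(g(b)\otimes1_k)$ and preserves the norm in every representation. Put $\phi(u)=V(g(b)\otimes u)V^*$.
\end{proof}

\section{A word on the method}

Lemma \ref{glimm} halves a positive element near any one point of the spectrum. The difficulty is to combine finitely many local halvings when there is no bound on their number, for a procedure which loses a fixed amount of room at each step will eventually run out. We therefore work with conditions which are open and dense. Any finite number of these can be met at once.

The model is the fact that a column of $n$ functions on a space of dimension less than $2n$ can be perturbed so as to have no zero. Bounded comparison takes over the role of the dimension bound. The range of a long column is small compared with the module containing it. Comparison provides a second column with nearly orthogonal range, and adding a small multiple of it removes the zeros.

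This reasoning fails in quotients where the classes involved are infinite, since there a column can be surjective. Such quotients, however, contain cones over arbitrarily large matrix algebras, and a fixed tuple in an exact algebra cannot be carried by any representation onto a well chosen tuple of large unitary matrices. This supplies the perturbation in the remaining case.

The resulting general position statement is used twice. In Section \ref{signs} it yields the Global Glimm Property. Theorem \ref{thiel} then allows us to divide ranks, and in Section \ref{uniform} general position converts this into division of Cuntz classes with a uniform constant.

\section{Perturbing columns}\label{perturb}

Throughout this section $A$ has bounded comparison with constant $m$, and
\[
n=m(m+1)+5m^2.
\]
Our aim is Proposition \ref{generic}. We begin by isolating what exactness contributes.

\begin{lem}\label{unitaries}
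Let $E$ be an exact C$^*$-algebra, let $s_1,\dots,s_5\in E$, and let $\delta>0$. There are $k$ and unitaries $u_1,\dots,u_5\in\M_k$ with the following property. If $\pi$ is a representation of $E$ on $H$ and $\psi:\M_k\to B(H)$ is completely isometric, then $\pi(s_i)\neq\delta\psi(u_i)$ for some $i$.
\end{lem}

\begin{proof}
Put $t_i=s_i\theta(s_i^*s_i)$, where $\theta(t)=\min(1,\delta t^{-1/2})$. Then $\|t_i\|\leq\delta$, and $\pi(t_i)=\pi(s_i)$ whenever $\|\pi(s_i)\|\leq\delta$. Let $g_1,\dots,g_5$ be the canonical unitary generators of $\mathrm{C}^*_r(F_5)$. By Haagerup and Thorbj\o rnsen \cite{HT}, there are unitaries $U_i^{(k)}\in\M_k$ such that $g_i\mapsto(U_i^{(k)})_k$ defines an embedding of $\mathrm{C}^*_r(F_5)$ into $\prod\M_k/\bigoplus\M_k$. As $E$ is exact,
\[
\textstyle(E\otimes\prod\M_k)/(E\otimes\bigoplus\M_k)=E\otimes(\prod\M_k/\bigoplus\M_k).
\]
Hence
\[
\limsup_k\Big\|\sum_it_i\otimes U_i^{(k)}\Big\|\leq\Big\|\sum_it_i\otimes g_i\Big\|\leq2\sqrt5\,\delta<5\delta.
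\]
Here we have used the bound $2\max(\|\sum t_i^*t_i\|,\|\sum t_it_i^*\|)^{1/2}$ for the middle term \cite[Proposition 1.1]{HP}. Fix $k$ with $\|\sum t_i\otimes U_i^{(k)}\|<5\delta$, and let $u_i$ be the complex conjugate of $U_i^{(k)}$. If $\pi(s_i)=\delta\psi(u_i)$ for all $i$, then $\pi(t_i)=\delta\psi(u_i)$, and we reach the contradiction
\[
5\delta>\Big\|\sum_i\pi(t_i)\otimes\bar u_i\Big\|=\delta\Big\|\sum_iu_i\otimes\bar u_i\Big\|=5\delta.\qedhere
\]
\end{proof}

\begin{lem}\label{local}
Let $y\in A_+$, $u\ll[y]$, $s\in\M_{n,1}(A)$, $\delta>0$ and $K\in\mathbb N$ be given. There are a column $w\in\M_{n,1}(\her(y))$, with entries of norm at most $\delta$, and a class $z\in\Cu(A)$ such that
\[
u\leq(m+1)[s+w]+z,\qquad K\wh z\leq\wh{[y]}.
\]
If $A$ is exact, then we may take $z=0$.
\end{lem}

\begin{proof}
Choose positive contractions $y_1,y_2,y_3\in\mathrm{C}^*(y)$ with
\[
y_1y_2=y_2,\qquad y_2y_3=y_3,\qquad u\leq[(y_3-\tfrac12)_+].
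\]
Put $g=(y_1-\frac12)_+$. Since $gy_2=\frac12y_2$, we have $[y_2]\ll[(g-\frac14)_+]$. Let $\beta$ consist of the first $m(m+1)$ entries of $s$, and divide it into columns $\beta_1,\dots,\beta_m$ of length $m+1$. Fix $R>(4m/\delta)^2$, and define elements of $\M_{m+1}(\her(y))$ by
\[
Y=y_1\otimes1_{m+1},\qquad t=\sum_{j=1}^mY\beta_jy_2\beta_j^*Y,\qquad c=(Y-Rt-\tfrac12)_+.
\]
We have $Y-\frac12\leq c+Rt$ and $[t]\leq m[y_2]$. Lemma \ref{cuts}(ii) therefore gives
\begin{equation}\label{room}
(m+1)[g]\leq[c]+m[y_2].
\end{equation}

We claim that if $z_0\in\Cu(A)$ satisfies
\begin{equation}\label{cover}
[(g-\tfrac14)_+]\leq\infty([c]+z_0),
\end{equation}
then there is a column $v$ of $m(m+1)$ contractions in $\her(y)$ with
\begin{equation}\label{claim}
u\leq[\beta+\delta v]+mz_0.
\end{equation}
By \eqref{cover}, $[y_2]$ is below a finite multiple of $[c]+z_0$. If a functional $\lambda$ is finite on $[c]+z_0$, it is thus finite on $[y_2]$, and cancelling in \eqref{room} gives $\lambda([y_2])\leq\lambda([c])$. So the rank of $[y_2]$ is at most that of $[c]+z_0$, and bounded comparison yields $[y_2]\leq m[c]+mz_0$. By Lemma \ref{cuts}(i) we may write
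\[
y_3=\sum_{j=1}^mv_j^*v_j+r,\qquad v_j\in c^{1/2}\M_{m+1,1}(A),\quad r\geq0,\quad[r]\leq mz_0.
\]
Since $v_j^*v_j\leq y_3$, the entries of $v_j$ are contractions in $\her(y)$, and $v_jy_2^{1/2}=v_j$. Let $v$ be the column formed from $v_1,\dots,v_m$. From $c^{1/2}(Y-Rt-\frac12)c^{1/2}\geq0$ we obtain
\[
v_j^*Yv_j\geq Rv_j^*tv_j+\tfrac12v_j^*v_j.
\]
Putting $a=\sum_jv_j^*Yv_j$, we deduce that
\[
y_3\leq2a+r,\qquad\|v_j^*Y\beta_jy_2^{1/2}\|^2\leq\|v_j^*tv_j\|\leq1/R.
\]
The element
\[
x=\delta^{-1}\sum_{j=1}^mv_j^*Y(\beta_j+\delta v_j)y_2^{1/2}
\]
consequently satisfies $\|x-a\|\leq m/(\delta\sqrt R)<\frac14$. By Lemma \ref{cuts}(iii) we have $[(a-\frac14)_+]\leq[x]\leq[\beta+\delta v]$. As $y_3-\frac12\leq2(a-\frac14)_++r$, Lemma \ref{cuts}(ii) now gives \eqref{claim}.

It remains to choose $z_0$. Let $J$ be the ideal generated by the entries of $c$. Modulo $J$, \eqref{room} gives $(m+1)[g]\leq m[g]$, and hence $k[g]\leq m[y]$ for every $k$. Let $\Omega$ be the set of $\pi\in\Spec(A)$ with $\pi(J)=0$ and $\|\pi(g)\|\geq\frac14$. By Lemma \ref{cone}, for each $k$ there is a cone $\phi_k:\M_k\to\M_m(\her(y))$ such that $\pi\circ\phi_k$ is completely isometric for all $\pi\in\Omega$. Observe that \eqref{cover} holds as soon as no $\pi\in\Omega$ annihilates $z_0$.

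In general, take $k=Km^2$ and $z_0=[\phi_k(e_{11})]$, so that $kz_0\leq m[y]$. Let $w$ be $\delta v$ followed by zeros, and put $z=mz_0$. The conclusion follows from \eqref{claim}.

If $A$ is exact, arrange the last $5m^2$ entries of $s$ into matrices $s_1,\dots,s_5\in\M_m(A)$, and take $k$ and $u_i$ from Lemma \ref{unitaries}. Let $z_0$ be the class of the column formed from the entries of the five matrices $s_i-\delta\phi_k(u_i)$. No $\pi\in\Omega$ annihilates $z_0$, so the claim provides $v$. Let $w$ be $\delta v$ followed by the entries of the matrices $-\delta\phi_k(u_i)$. Both $[\beta+\delta v]$ and $z_0$ are below $[s+w]$, and \eqref{claim} gives $u\leq(m+1)[s+w]$.
\end{proof}

\begin{prop}\label{generic}
Let $s,l,r\in A$ and $y\in A_+$ satisfy $n[y]\leq[l]$ and $[y]\leq[r]$. Let $u\ll[y]$ and $K\in\mathbb N$.
\begin{enumerate}
\item[(i)] The set of $b\in A$ such that $u\ll(m+1)[s+lbr]+z$ for some $z$ with $K\wh z\leq\wh{[y]}$ is open and dense.
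\item[(ii)] If $A$ is exact, the set of $b\in A$ such that $u\ll(m+1)[s+lbr]$ is open and dense.
\end{enumerate}
\end{prop}

\begin{proof}
If $u\ll(m+1)[x]+z$, then the same holds with $[(x^*x-\epsilon)_+]$ in place of $[x]$ for some $\epsilon>0$. This class is below $[x']$ for all $x'$ near $x$. So both sets are open.

Since $s$ may be replaced by $s+lb_0r$, it suffices for density to find arbitrarily small $b$ in these sets. Choose $y_0=(y-\epsilon)_+$ and $u'$ with $u\ll u'\ll[y_0]$. Choose a positive $e\in\mathrm{C}^*((y-\epsilon/2)_+)$ with $ey_0=y_0$. By Lemma \ref{cuts}(i) there are $X\in\M_{1,n}(A)$ and $Z\in A$ with
\[
X^*l^*lX=e\otimes1_n,\qquad Z^*rr^*Z=e.
\]
Put $s'=X^*l^*sr^*Z\in\M_{n,1}(A)$. For $w\in\M_{n,1}(\her(y_0))$ and $b=XwZ^*$ we have
\[
X^*l^*(s+lbr)r^*Z=s'+w,
\]
whence $[s'+w]\leq[s+lbr]$. Now apply Lemma \ref{local} to $y_0$, $u'$ and $s'$, with $\delta$ as small as we please.
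\end{proof}

\begin{cor}\label{nonzero}
Suppose in addition that $A$ is exact and nowhere scattered. Let $s,l,r\in A$, and let $C\subseteq\Spec(A)$ be a compact set such that $\pi(l)\neq0$ and $\pi(r)\neq0$ for all $\pi\in C$. Then there are arbitrarily small $b\in A$ with $\pi(s+lbr)\neq0$ for all $\pi\in C$.
\end{cor}

\begin{proof}
By Lemma \ref{glimm} and compactness, there are $\epsilon>0$ and finitely many $y_j\in A_+$ with $n[y_j]\leq[l],[r]$ such that no $\pi\in C$ annihilates all of the $(y_j-\epsilon)_+$. Intersect the dense open sets given by Proposition \ref{generic}(ii) for $u_j=[(y_j-\epsilon)_+]$.
\end{proof}

\section{Full orthogonal elements}\label{signs}

In this section we deduce the Global Glimm Property from comparison. In the exact case we start from a positive element and lower it in finitely many steps. Each step creates negative spectrum over one more open set, and leaves some positive spectrum throughout a given compact set.

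\begin{lem}\label{lower}
Let $A$ be exact and nowhere scattered, with bounded comparison. Let $a\in A_+$, $\epsilon>0$ and $C=\{\pi\in\Spec(A):\|\pi(a)\|\geq\epsilon\}$. Let $y,y'\in A$ be orthogonal positive contractions with $[y]\leq[y']$. Suppose that $h\in A$ is self-adjoint and that $\pi(h_+)\neq0$ for all $\pi\in C$. Then there is a self-adjoint $h'\leq h$ in $A$ such that
\begin{enumerate}
\item[(i)] $\pi(h'_+)\neq0$ for all $\pi\in C$;
\item[(ii)] $\pi(h'_-)\neq0$ for all $\pi\in\Spec(A)$ with $\|\pi(y)\|=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose continuous $f,g:[0,1]\to[0,1]$ vanishing at $0$, with $fg=g$ and $g(1)=1$. Choose $\eta>0$ with $\|\pi(h)\|\geq2\eta$ on $C$. Put $s=(1-f(y))h$. The set $C'=\{\pi\in C:\|\pi(s)\|\leq\eta\}$ is closed in $C$, hence compact. For $\pi\in C'$ we have $\pi(f(y)h)\neq0$, and so also $\pi(y')\neq0$. Apply Corollary \ref{nonzero} with $l=y'$ and $r=f(y)h$. We obtain an element $b=y'b_0f(y)$ with $\|bh\|\leq\eta$ such that $\pi(s+bh)\neq0$ on $C'$, and therefore on all of $C$.

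Note that $b^2=0$ and $yb=f(y)b=0$. Put
\[
d=(1-f(y))(1+b)=1-f(y)+b,\qquad q=(1-b)g(y).
\]
Then $dq=0$, and $\pi(dh)=\pi(s+bh)\neq0$ for $\pi\in C$. Moreover $yq=yg(y)$, so $\|\pi(q)\|\geq1$ whenever $\|\pi(y)\|=1$.

Let $I$ be the ideal generated by $h_-$, and let $(e_\alpha)$ be an approximate unit for $I$ which is quasicentral in $A$. With $\kappa=\|h\|+1$, put
\[
h_\alpha=h-\kappa(1-e_\alpha)qq^*(1-e_\alpha)\leq h.
\]
Every $h_\alpha$ satisfies (ii). Indeed, if $\pi(I)\neq0$, then already $\pi(h)\not\geq0$. If $\pi(I)=0$ and $\|\pi(y)\|=1$, then $\pi(h_\alpha)=\pi(h)-\kappa\pi(qq^*)\not\geq0$.

Suppose that no $h_\alpha$ satisfies (i), and choose $\pi_\alpha\in C$, acting on $H_\alpha$, with $\pi_\alpha(h_\alpha)\leq0$. Let $Q$ be the quotient of $\prod_\alpha B(H_\alpha)$ by the ideal of nets tending to zero in norm. Let $\rho:A\to Q$ be induced by $(\pi_\alpha)$, and let $e\in Q$ be the class of $(\pi_\alpha(e_\alpha))$. Then $e$ commutes with $\rho(A)$, and
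\[
(1-e)\rho(I)=0,\qquad\rho(h)\leq\kappa(1-e)^2\rho(qq^*),\qquad\|\rho(a)\|\geq\epsilon.
\]
Take an irreducible representation $\sigma$ of $\mathrm{C}^*(\rho(A),e,1)$ with $\|\sigma(\rho(a))\|\geq\epsilon$. Since $e$ is central, $\sigma(e)$ is a scalar $t$. Thus $\pi=\sigma\circ\rho$ is irreducible and belongs to $C$, and
\[
\pi(h)\leq\kappa(1-t)^2\pi(qq^*).
\]
As $\pi(h_+)\neq0$, we have $t\neq1$. It follows that $\pi(I)=0$, so $\pi(h)\geq0$. But $dq=0$ gives $\pi(dhd^*)\leq0$. Hence $\pi(dh)=0$, a contradiction.
\end{proof}

\begin{prop}\label{ggp}
An exact nowhere scattered C$^*$-algebra with bounded comparison has the Global Glimm Property.
\end{prop}

\begin{proof}
Let $a$ be a positive element and let $\epsilon>0$. The hypotheses pass to $A=\her(a)$, and we work in this algebra. Define $C$ as in Lemma \ref{lower}. For $\pi_0\in C$, Lemma \ref{glimm} gives a cone $\phi:\M_2\to A$ with $\pi_0\circ\phi\neq0$. Put $y'=\phi(e_{22})$ and $y=F(\phi(e_{11}))$, where $F(t)=\min(1,2t/\|\pi_0(\phi(e_{11}))\|)$. Then $\|\pi(y)\|=1$ on a neighbourhood of $\pi_0$. Finitely many such neighbourhoods cover $C$.

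Start with $h=a$, and apply Lemma \ref{lower} once for each of the corresponding pairs $y,y'$. Since $h$ decreases at each step, conclusion (ii) of the earlier steps persists. We end with a self-adjoint $h$ such that $\pi(h_+)$ and $\pi(h_-)$ are nonzero for all $\pi\in C$. By Corollary \ref{nonzero}, some element $h_+bh_-$ vanishes nowhere on $C$. Its square is zero, and the ideal it generates contains $(a-\epsilon)_+$.
\end{proof}

Under strict comparison the error term in Proposition \ref{generic}(i) can be absorbed, and exactness becomes unnecessary. The next theorem is not needed in later sections.

\begin{thm}\label{nonexact}
Every nowhere scattered C$^*$-algebra $A$ with strict comparison has the Global Glimm Property. If moreover all functionals on $\Cu(A)$ are induced by traces, then $A$ is pure.
\end{thm}

\begin{proof}
We may assume that $A$ is stable. Fix $x\in\Cu(A)$, and call a class $t$ \emph{small} if $\wh t\leq\frac23\wh x$. We claim that if $t$ is small, $12y\leq x$ and $w_0\ll t+y$, then $w_0\leq\infty t'$ for some small $t'$.

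The class $w=t+y$ satisfies $\wh w\leq\frac34\wh x$, so $w\leq x$. Choose $w_0\ll w_1\ll w$, and use (O5) to find $c$ with $w_1+c\leq x\leq w+c$. A functional vanishing on $c$ takes the value $0$ or $\infty$ on $x$. Strict comparison therefore gives $6x\leq x+\infty c$. Apply Lemma \ref{cone} to the ideal generated by $c$. Since $w_1\ll x$, we obtain a class $z_0=[\phi(e_{11})]$ with
\[
6z_0\leq x,\qquad w_1\leq\infty(c+z_0).
\]
Let $l,r\in A_+$ represent $c+z_0$ and $w_1$, respectively. An irreducible representation which does not annihilate $r$ does not annihilate $l$. By Lemma \ref{glimm} and compactness there are $u_j\ll[y_j]$, $1\leq j\leq N$, with $n[y_j]\leq[l],[r]$ and $w_0\leq\infty\sum_ju_j$. Here $n$ is as in Section \ref{perturb}, with $m=2$. Proposition \ref{generic}(i) gives a single $b\in A$ and classes $z_j$ with
\[
u_j\leq3[lbr]+z_j,\qquad12N\wh{z_j}\leq\wh x\qquad(1\leq j\leq N).
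\]
Put $t'=[lbr]+z_1+\dots+z_N$. Then $w_0\leq\infty t'$. Also $2[lbr]\leq[l]+[r]\leq x+z_0$, so $\wh{t'}\leq(\frac7{12}+\frac1{12})\wh x$. This proves the claim.

Now let $x'\ll x$. By Lemma \ref{glimm} and compactness, $x'\ll\infty(p_1+\dots+p_k)$ for some classes with $12p_i\leq x$. Suppose that $x'\ll\infty(t+p_i+\dots+p_k)$ with $t$ small. In this relation we can replace $t+p_i$ by some $w_0\ll t+p_i$, and then by a small $t'$. Starting from $t=0$, we arrive at a small $t$ with $x'\ll\infty t$.

Choose $t_0\ll t$ with $x'\ll\infty t_0$, and repeat the argument with $t_0\ll t$ in place of $x'\ll x$. This gives $z$ with $x'\ll\infty z$ and $\wh z\leq\frac49\wh x$, so that $2z\leq x$. Thus $A$ has the Global Glimm Property. The last assertion follows because the Global Glimm Property and strict comparison by traces imply pureness \cite[Theorem 4.4]{Th}.
\end{proof}

\section{Halving with a uniform constant}\label{uniform}

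The Global Glimm Property gives $2z\leq x$ and $x'\leq Nz$ with no control over $N$. Here we show that $N$ can be chosen to depend only on the comparison constant. Throughout this section $A$ is stable, exact and nowhere scattered, and has bounded comparison with constant $m$. We first find two large pieces, without asking that they be equivalent.

\begin{lem}\label{split}
Put $L=m^2(4m+1)$. If $x'\ll x$ in $\Cu(A)$, then there are $x_1,x_2$ with $x_1+x_2\leq x$, $x'\ll Lx_1$ and $x'\ll Lx_2$.
\end{lem}

\begin{proof}
Choose $x'\ll p\ll q\ll x$. By Proposition \ref{ggp} there are $z'\ll z''\ll z$ with $2z\leq x$ and $q\ll\infty z'$. Apply (O5) to $z''+z\leq x$. We obtain $x_0\geq z''$ with $z'+x_0\leq x\leq z''+x_0$, and so $x\leq2x_0$. By Theorem \ref{thiel} there is $u$ with
\[
4m\wh u\leq\wh q,\qquad\wh p\leq(4m+1)\wh u.
\]
Bounded comparison gives $u\leq mx_0$ and $p\leq m(4m+1)u$. Choose $u'\ll u$ with $x'\ll m(4m+1)u'$.

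Let $u=[a]$ and $x_0=[b]$ with $a,b\in A_+$, and choose $\epsilon>0$ with $u'\ll[(a-\epsilon)_+]$. By Lemma \ref{cuts}(i), $(a-\epsilon)_+=\sum_{j=1}^mv_j^*v_j$ with $v_jv_j^*\in\her(b)$. Put $w=[\sum_jv_jv_j^*]$. Since $[v_j]\leq u,w$, we have
\[
w\leq x_0,\qquad w\leq mu,\qquad u'\ll mw.
\]
Choose $x_1\ll w$ with $u'\leq mx_1$. Then $x'\ll Lx_1$. By (O5) there is $c$ with $x_1+c\leq x_0\leq w+c$. Put $x_2=c+z'$, so that $x_1+x_2\leq x$.

Let $\lambda$ be a functional which is finite on $x_2$. It is finite on $z'$, hence on $q$. Moreover
\[
\lambda(q)\leq2\lambda(x_0)\leq2m\lambda(u)+2\lambda(c)\leq\tfrac12\lambda(q)+2\lambda(x_2).
\]
It follows that $\wh q\leq4\wh{x_2}$. Therefore $x'\ll q\leq4mx_2\leq Lx_2$.
\end{proof}

\begin{prop}\label{halve}
There is a constant $M$, depending only on $m$, such that whenever $x'\ll x$ in $\Cu(A)$ there is $v$ with $2v\leq x$ and $x'\ll Mv$.
\end{prop}

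\begin{proof}
Let $n$ be as in Section \ref{perturb}, and choose $x'\ll x''\ll x$. Applying Lemma \ref{split} $n$ times, each time to the last piece obtained, we find $x_0,\dots,x_n$ with
\[
x_0+\dots+x_n\leq x,\qquad x''\ll L^nx_i\quad(0\leq i\leq n).
\]
By (O6), $x'$ is way below a sum of $L^n$ classes, each below $x''$ and $x_0$. Each of these is below $L^nx_1$, so (O6) can be applied to it in turn, and so on. After $n+1$ rounds we have $N=L^{n(n+1)}$ classes $y_j$, each below all of $x_0,\dots,x_n$, with $x'\ll\sum_jy_j$. Choose $u_j\ll y_j$ with $x'\ll\sum_ju_j$.

Let $r,l\in A_+$ represent $x_0$ and $x_1+\dots+x_n$, respectively. Then $y_j\leq[r]$ and $ny_j\leq[l]$. By Proposition \ref{generic}(ii) there is a single $b\in A$ with $u_j\leq(m+1)[lbr]$ for every $j$. The class $v=[lbr]$ satisfies $2v\leq[l]+[r]\leq x$ and $x'\ll N(m+1)v$.
\end{proof}

\section{An algebra of quadratic dimension growth}

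We now show that the results of Section \ref{signs} fail without a comparison hypothesis. Characteristic classes were used to obstruct divisibility by Robert and R\o rdam \cite{RR}, and quadratic dimension growth appears in Toms's algebra without uniform property $\Gamma$ \cite{T3}. The Borsuk--Ulam type computation below is classical in the theory of mass partitions (cf.\ \cite{FH}, \cite{Ra}).

\begin{thm}\label{example}
There is a unital separable approximately subhomogeneous C$^*$-algebra $D$ which has no two full orthogonal positive elements, and all of whose primitive quotients are isomorphic to $\M_{2^\infty}$. In particular, $D$ is nuclear and nowhere scattered, but does not have the Global Glimm Property.
\end{thm}

\begin{proof}
Let $\sigma,\sigma'\in\M_2$ be anticommuting self-adjoint unitaries, and put $d_i=2^{i-1}$. Let $D_k$ be the algebra of continuous functions $f:S^{d_{2k-1}}\times S^{d_{2k}}\to\M_2$ such that
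\[
f(-\xi,\eta)=\sigma f(\xi,\eta)\sigma,\qquad f(\xi,-\eta)=\sigma'f(\xi,\eta)\sigma'.
\]
This is the section algebra of a locally trivial $\M_2$-bundle over $\mathbb{RP}^{d_{2k-1}}\times\mathbb{RP}^{d_{2k}}$. Put $D=\bigotimes_{k\geq1}D_k$. We regard $D$ as an algebra of continuous functions from $\Omega=\prod_iS^{d_i}$ to $\M_{2^\infty}$. Evaluation at each point of $\Omega$ is surjective. An irreducible representation of $D$ is scalar on the centre of each $D_k$, and so factors through one of these evaluations. Hence every primitive quotient is $\M_{2^\infty}$. No irreducible image of $D$ contains a nonzero compact operator, so $D$ is nowhere scattered.

We claim that every self-adjoint $h\in D$ is scalar at some point of $\Omega$. By density and compactness, we may assume that $h\in D_1\otimes\dots\otimes D_k$. The $k$-fold tensor products of $1,\sigma,\sigma',i\sigma\sigma'$ form a real basis of the self-adjoint part of $\M_{2^k}$. They are eigenvectors for the conjugation action of $(\mathbb Z/2)^{2k}$, and each character of this group occurs exactly once. The traceless part of $h$ is therefore a section of the real vector bundle
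\[
E=\bigoplus_{0\neq\alpha\in\{0,1\}^{2k}}L_1^{\otimes\alpha_1}\otimes\dots\otimes L_{2k}^{\otimes\alpha_{2k}}
\quad\text{over}\quad X=\prod_{i=1}^{2k}\mathbb{RP}^{d_i},
\]
where $L_i$ is the tautological line bundle of the $i$th factor. The top Stiefel--Whitney class of $E$ is
\[
\prod_{\alpha\neq0}(\alpha_1t_1+\dots+\alpha_{2k}t_{2k})\in H^*(X;\mathbb F_2)=\mathbb F_2[t_1,\dots,t_{2k}]/(t_1^{d_1+1},\dots,t_{2k}^{d_{2k}+1}).
\]
Order monomials lexicographically with $t_{2k}>\dots>t_1$. Exactly $2^{i-1}=d_i$ of the factors have leading term $t_i$. So the monomial $\prod_it_i^{d_i}$ occurs with coefficient one, and the class is nonzero. Every section of $E$ thus has a zero, which proves the claim.

If $a,b\in D_+$ are orthogonal, then one of them vanishes at any point where $a-b$ is scalar. So they are not both full. In particular $D$ has no full square-zero element.
\end{proof}

\begin{rem}
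The $k$th stage above has matrix size $N=2^k$ and spectrum of dimension $N^2-1$. No smaller dimension would do. For an $\M_N$-bundle over a finite complex of dimension less than $N^2-1$, the real bundle of traceless self-adjoint elements has a nowhere vanishing section. The positive and negative parts of this section are full.
\end{rem}

\section{The main result}

\begin{thm}\label{pure}
Every exact nowhere scattered C$^*$-algebra with bounded comparison is pure.
\end{thm}

\begin{proof}
We may assume that the algebra $A$ is stable. Let $m$ be its comparison constant. Iterating Proposition \ref{halve}, we find $M'\geq2$ such that for all $x'\ll x$ there is $v$ with $mv\leq x$ and $x'\leq M'v$. Put $k=mM'$. We claim that
\begin{equation}\label{gap}
k\wh u\leq\wh x\quad\Longrightarrow\quad u\leq x.
\end{equation}
Indeed, bounded comparison gives $ku\leq mx$. Given $u'\ll u$, choose $x'\ll x$ with $ku'\leq mx'$, and take $v$ as above. Then $ku'\leq kv$, so $\wh{u'}\leq\wh v$, and $u'\leq mv\leq x$. Taking the supremum over $u'$ proves \eqref{gap}.

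If $u<_sy_0,\dots,y_{k-1}$, then $k\wh u\leq\sum_j\wh{y_j}$. By \eqref{gap}, $A$ therefore has $(k-1)$-comparison. Next let $x'\ll x$ and $N\geq1$. Proposition \ref{ggp} and Theorem \ref{thiel} give $u$ with $kN\wh u\leq\wh x$ and $\wh{x'}\leq(kN+1)\wh u$. Then $Nu\leq x$ by \eqref{gap}, and $x'\leq mk(N+1)u$ by bounded comparison. So $A$ is $(mk-1)$-almost divisible, and Theorem \ref{aptv} shows that it is pure.
\end{proof}

\begin{thm}\label{main}
For a separable nuclear C$^*$-algebra $A$ the following are equivalent:
\begin{enumerate}
\item[(i)] $A\cong A\otimes\Z$;
\item[(ii)] $A$ is nowhere scattered and has strict comparison;
\item[(iii)] $A$ is nowhere scattered and has $d$-comparison for some $d$;
\item[(iv)] $A$ is nowhere scattered and has bounded comparison.
\end{enumerate}
\end{thm}

\begin{proof}
A $\Z$-stable algebra has almost unperforated Cuntz semigroup \cite{Ro}. It is nowhere scattered, because $\Z$-stability passes to ideals and quotients \cite{TW} and fails for nonzero elementary algebras. So (i) implies (ii). Almost unperforation is $0$-comparison, so (ii) implies (iii). We saw in Subsection \ref{compdiv} that (iii) implies (iv).

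Assume (iv). Then $A$ is pure by Theorem \ref{pure}. To apply Theorem \ref{absorb} we need its form of divisibility, which is a standard consequence of pureness. Let $x\in\Cu(A)$ and $N\geq1$. Choose $x_1\ll x_2\ll\cdots$ with supremum $x$, and numbers $0<\theta_1<\theta_2<\cdots$ with limit $\theta\in(\frac1{N+1},\frac1N)$. For each $i$, choose positive integers $j,l$ with $\theta_i\leq\frac j{l+1}<\frac jl<\theta_{i+1}$. Almost divisibility, applied to $jx_i\ll jx_{i+1}$, gives $u_i$ with
\[
\theta_i\wh{x_i}\leq\wh{u_i}\leq\tfrac jl\,\wh{x_{i+1}}.
\]
By strict comparison the $u_i$ increase. Their supremum $u$ has rank $\theta\wh x$, and strict comparison gives $Nu\leq x\leq(N+1)u$. Theorem \ref{absorb} now yields (i).
\end{proof}

\begin{rem}
An infinite dimensional unital simple AH algebra with slow dimension growth satisfies (ii) by \cite{T1}. Thus Theorem \ref{main} contains the theorem of \cite{DPT}, including its extension to exponentially slow growth. By \cite{R1}, condition (iii) covers all separable nowhere scattered algebras of finite nuclear dimension, which is the absorption theorem of \cite{O2}.

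Outside the exact setting our arguments leave two questions open. We do not know whether Proposition \ref{ggp} holds there; this would include the question of Kirchberg and R\o rdam \cite{KR} whether all weakly purely infinite algebras are purely infinite. Nor do we know whether the assumption on traces can be dropped from the last assertion of Theorem \ref{nonexact}.
\end{rem}

\begin{thebibliography}{99}

\bibitem{APT} R. Antoine, F. Perera and H. Thiel, \emph{Tensor products and regularity properties of Cuntz semigroups}, Mem. Amer. Math. Soc. \textbf{251} (2018), no. 1199.

\bibitem{APTV} R. Antoine, F. Perera, H. Thiel and E. Vilalta, \emph{Pure C$^*$-algebras}, arXiv:2406.11052.

\bibitem{DPT} M. Dadarlat, N. C. Phillips and A. S. Toms, \emph{A direct proof of $\Z$-stability for AH algebras of bounded topological dimension}, arXiv:0806.2855.

\bibitem{ERS} G. A. Elliott, L. Robert and L. Santiago, \emph{The cone of lower semicontinuous traces on a C$^*$-algebra}, Amer. J. Math. \textbf{133} (2011).

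\bibitem{EHSSTW} S. Evington, S. Hua, C. Schafhauser, A. Seth, A. Tikuisis and S. White, \emph{Regular simple nuclear C$^*$-algebras}, arXiv:2610.09390.

\bibitem{FH} E. Fadell and S. Husseini, \emph{An ideal-valued cohomological index theory with applications to Borsuk--Ulam and Bourgin--Yang theorems}, Ergodic Theory Dynam. Systems \textbf{8$^*$} (1988).

\bibitem{F} Q. Fan, \emph{Certain Cuntz semigroup properties of extension C$^*$-algebras}, arXiv:2609.27694.

\bibitem{H} U. Haagerup, \emph{Quasitraces on exact C$^*$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{36} (2014).

\bibitem{HP} U. Haagerup and G. Pisier, \emph{Bounded linear operators between C$^*$-algebras}, Duke Math. J. \textbf{71} (1993).

\bibitem{HT} U. Haagerup and S. Thorbj\o rnsen, \emph{A new application of random matrices: $\mathrm{Ext}(\mathrm{C}^*_{\mathrm{red}}(F_2))$ is not a group}, Ann. of Math. \textbf{162} (2005).

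\bibitem{JP} M. Junge and G. Pisier, \emph{Bilinear forms on exact operator spaces and $B(H)\otimes B(H)$}, Geom. Funct. Anal. \textbf{5} (1995).

\bibitem{KR} E. Kirchberg and M. R\o rdam, \emph{Infinite non-simple C$^*$-algebras: absorbing the Cuntz algebra $\mathcal O_\infty$}, Adv. Math. \textbf{167} (2002).

\bibitem{L} T. A. Loring, \emph{Lifting solutions to perturbing problems in C$^*$-algebras}, Fields Institute Monographs 8, Amer. Math. Soc., 1997.

\bibitem{O1} OpenAI, \emph{Cuntz comparison and Jiang--Su absorption}, preprint, September 2026, github.com/openai/math.

\bibitem{O2} OpenAI, \emph{Nuclear dimension and Jiang--Su stability without elementary subquotients}, preprint, September 2026, github.com/openai/math.

\bibitem{O3} OpenAI, \emph{Weak pure infiniteness and $\mathcal O_\infty$ absorption}, preprint, September 2026, github.com/openai/math.

\bibitem{Ra} E. A. Ramos, \emph{Equipartition of mass distributions by hyperplanes}, Discrete Comput. Geom. \textbf{15} (1996).

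\bibitem{R1} L. Robert, \emph{Nuclear dimension and $n$-comparison}, M\"unster J. Math. \textbf{4} (2011).

\bibitem{R2} L. Robert, \emph{The cone of functionals on the Cuntz semigroup}, Math. Scand. \textbf{113} (2013).

\bibitem{RR} L. Robert and M. R\o rdam, \emph{Divisibility properties for C$^*$-algebras}, Proc. Lond. Math. Soc. \textbf{106} (2013).

\bibitem{Ro} M. R\o rdam, \emph{The stable and the real rank of $\Z$-absorbing C$^*$-algebras}, Internat. J. Math. \textbf{15} (2004).

\bibitem{STW} C. Schafhauser, A. Tikuisis and S. White, \emph{Nuclear C$^*$-algebras: 99 problems}, arXiv:2506.10902.

\bibitem{Th} H. Thiel, \emph{Ranks of operators and pureness of C$^*$-algebras}, arXiv:2610.06761.

\bibitem{TV1} H. Thiel and E. Vilalta, \emph{Nowhere scattered C$^*$-algebras}, J. Noncommut. Geom. \textbf{18} (2024).

\bibitem{TV2} H. Thiel and E. Vilalta, \emph{The Global Glimm Property}, Trans. Amer. Math. Soc. \textbf{376} (2023).

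\bibitem{T1} A. S. Toms, \emph{Comparison theory and smooth minimal C$^*$-dynamics}, Comm. Math. Phys. \textbf{289} (2009).

\bibitem{T2} A. S. Toms, \emph{K-theoretic rigidity and slow dimension growth}, Invent. Math. \textbf{183} (2011).

\bibitem{T3} A. S. Toms, \emph{Schubert calculus and uniform property $\Gamma$}, arXiv:2606.12188.

\bibitem{TW} A. S. Toms and W. Winter, \emph{Strongly self-absorbing C$^*$-algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007).

\bibitem{W} W. Winter, \emph{Nuclear dimension and $\Z$-stability of pure C$^*$-algebras}, Invent. Math. \textbf{187} (2012).

\end{thebibliography}

\end{document}
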